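\documentclass[12pt,a4paper]{amsproc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\SL}{\operatorname{SL}}

\title[Proper actions without Hilbert embeddings]{A group that acts properly on a uniformly convex space and does not coarsely embed in Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated group that acts properly, by affine isometries, on a uniformly convex Banach space, and yet admits no coarse embedding into Hilbert space, into any $L_p$ with $1<p<\infty$, or into any uniformly curved space. The group also acts properly on spaces whose subspaces of any prescribed finite dimension are as close to Euclidean as desired. The actions come from twisted sums. An analytic family of representations acts on a Rochberg space of high order, which gives an almost invariant Hilbert norm on a multiple of the regular representation. A logarithmic cutoff of Kalton--Peck type carries this norm to every quotient with large injectivity radius. The group is a lacunary limit of virtually special groups into which relative expanders have been inserted.
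\end{abstract}
\maketitle

\section{Introduction}

We bring together four things that are seldom mentioned in the same place:
\begin{itemize}
\item[(a)] The triangular representations obtained by differentiating an analytic family of group actions.
\item[(b)] The logarithm in the Kalton--Peck map, which barely distinguishes vectors of comparable size.
\item[(c)] Small cancellation quotients, which change a group only at very large scales.
\item[(d)] The coarse geometry of groups inside uniformly convex spaces.
\end{itemize}

The problem lies in (d). Yu \cite{Yu} proved the coarse Baum--Connes conjecture for spaces of bounded geometry that coarsely embed in Hilbert space. Kasparov and Yu \cite{KY} obtained its injectivity part assuming only an embedding in a uniformly convex space. It is natural to ask whether the second hypothesis covers any new group.

\medskip
\noindent\textbf{Problem.} \emph{Is there a finitely generated group that coarsely embeds in a uniformly convex Banach space but not in Hilbert space? Can such a group even act properly on a uniformly convex space?}
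\medskip

We answer both questions affirmatively. A normed space is called \emph{$c$-Euclidean} if it carries a Hilbert norm $q$ with $q\le\|\cdot\|\le c\,q$.

\begin{theorem}\label{main}
Let $\omega:\N\to[2,\infty)$ be nondecreasing and unbounded. There is a finitely generated group $G$ with the following properties.
\begin{itemize}
\item[(a)] $G$ does not coarsely embed in any uniformly curved Banach space. In particular, it does not coarsely embed in Hilbert space or in $L_p$ for $1<p<\infty$.
\item[(b)] For all $k\in\N$ and $\eps>0$, $G$ acts properly by affine isometries on a separable Banach space in which every subspace of dimension at most $k$ is $(1+\eps)$-Euclidean and, for all $n$, every $n$-dimensional subspace is $\omega(n)$-Euclidean.
\item[(c)] $G$ acts properly by affine isometries on a uniformly convex and uniformly smooth Banach space. Hence it coarsely embeds in that space.
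\end{itemize}
\end{theorem}

Let us place this among earlier results. Every countable group acts properly on some reflexive space \cite{BG,HP}, so uniformity is the whole issue. Hyperbolic groups act properly on $\ell_p$ for large $p$ \cite{Yu2}, and some non-exact groups act properly on Hilbert space \cite{AO,Os}. All of these embed in Hilbert space. Groups that do not embed were constructed by Gromov \cite{Gro} and Osajda \cite{Os} from expanders, and by Arzhantseva and Tessera \cite{AT2} from relative expanders. We know of no earlier proof that any such group embeds in a uniformly convex space.

For sequences of graphs the analogous question is discussed in \cite{Pi}, \cite{MN} and \cite[\S9.4.1]{GJV}. The closest recent work is the preprint \cite{S}, which uses expanders of large girth to produce a superreflexive space whose sphere does not embed uniformly in Hilbert space. We claim no novelty at the level of graphs, and we do not use \cite{S}. A group is harder to handle because it contains graphs of all sizes overlapping one another, so it does not look like a tree at any large scale. An action must moreover be equivariant.

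Our key idea is taken from Castillo and Ferenczi \cite{CF}. They describe actions on twisted sums through maps that commute with the group up to a uniformly bounded error, the $G$-centralizers. They show that analytic families of actions induce triangular actions on twisted sums and on the higher order spaces of Rochberg \cite{Ro}. They also observe, with the Pytlik--Szwarc representation \cite{PS}, that without amenability such errors cannot in general be averaged away. We turn this failure into a tool. On the side of Banach spaces the argument runs as follows.
\begin{itemize}
\item For a cubulated group, a Rochberg space of high order provides a Hilbert norm on a multiple of the regular representation that is local, is invariant up to a factor $1+\eps$, and has an almost invariant vector.
\item Being local, this norm makes sense for vectors of small support on any quotient of large injectivity radius.
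\item A logarithmic cutoff extends it to all vectors. The result is exactly invariant, and almost Euclidean on every subspace of moderate dimension.
\end{itemize}
On the side of groups:
\begin{itemize}
\item Wise's malnormal special quotient theorem lets us add a relator graph and remain among cubulated groups, at the price of passing to a cover that we do not control.
\item A further cover has a uniform spectral gap relative to the first, and this suffices to forbid Hilbertian embeddings.
\end{itemize}

Several other ideas are borrowed. The analytic family is that of Guentner and Higson \cite{GH}, and the cutoff is modelled on \cite{KP}. Relative expanders are due to Arzhantseva and Tessera \cite{AT}, and examples of large girth to Delabie and Khukhro \cite{DK}. Passing to covers of labelled graphs in order to cubulate, and taking limits of the resulting groups, is the method of \cite{AO,Os,Os2}.

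\section{The Background}

Spaces are complex. A group generated by a finite set $S$ carries the word length $|g|$ and the metric $d(g,h)=|g^{-1}h|$. Quotients are generated by the image of $S$. We write $\lambda$ for the left regular representation on $\ell_2(Q;E)$, where $E$ is a Hilbert space, and $\|\cdot\|_2$ for the usual norm. An operator has \emph{propagation at most $r$} if its matrix entries vanish at pairs of points at distance greater than $r$.

A map $F$ from a group to a Banach space is a \emph{coarse embedding} if it is Lipschitz and $\|F(g)-F(h)\|\to\infty$ uniformly as $d(g,h)\to\infty$. An affine isometric action $g\cdot x=\pi(g)x+b(g)$ is \emph{proper} if $\|b(g)\|\to\infty$ as $|g|\to\infty$. In that case $b$ is a coarse embedding.

For a Banach space $Y$, let $\Delta_Y(\delta)$ be the supremum of the norms of $T\otimes \mathrm{Id}_Y$ on $L_2(Y)$, over all operators $T$ that are contractive on $L_1$ and $L_\infty$ and have norm at most $\delta$ on $L_2$. Following Pisier \cite{Pi}, $Y$ is \emph{uniformly curved} if $\Delta_Y(\delta)\to0$ as $\delta\to0$. Hilbert spaces and the spaces $L_p$, $1<p<\infty$, are uniformly curved.

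We shall use five known results.

\medskip
\noindent\textbf{Renorming.} If the two-dimensional subspaces of $X$ are $c$-Euclidean for some $c<\sqrt2$, then $X$ is uniformly non-square, hence superreflexive \cite{Ja}. A superreflexive space has an equivalent uniformly convex and uniformly smooth norm that is invariant under any given group of linear isometries \cite[Proposition 2.3]{BFGM}.

\medskip
\noindent\textbf{The Guentner--Higson cocycle.} Let $V$ be the vertex set of a finite-dimensional CAT(0) cube complex, with its edge-path metric. For $|z|<1$ put $w=\sqrt{1-z^2}$. Given adjacent vertices $x,y$, define $c_z(x,y)$ on $\ell_2(V)$ as follows. For every edge $\{u,v\}$ crossing the hyperplane between $x$ and $y$, with $u$ on the side of $x$, set
\[
c_z(x,y)\delta_u=w\delta_u-z\delta_v,\qquad c_z(x,y)\delta_v=w\delta_v+z\delta_u ,
\]
and let the other basis vectors be fixed. For arbitrary $x,y$, let $c_z(x,y)$ be the product of these operators along an edge path from $x$ to $y$. By \cite{GH}, the product does not depend on the path, and
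\begin{equation}\label{GHbound}
\sup\{\|c_z(x,y)\|: x,y\in V,\ |z|\le t\}<\infty\qquad\text{for every }t<1 .
\end{equation}

\medskip
\noindent\textbf{Congruence quotients.} Let $\Phi<\SL_2(\Z)$ be the free group of finite index generated by
$a=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$b=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
For a prime $p\ge5$, it maps onto $\SL_2(\F_p)$ with kernel $\Phi(p)$. Let $C_p$ be the corresponding Cayley graph. By Selberg's theorem (see \cite[Chapter 4]{Lu}) there is $\kappa>0$, independent of $p$, such that
\begin{equation}\label{selberg}
\max\{\|a\xi-\xi\|,\|b\xi-\xi\|\}\ge\kappa\|\xi\|
\end{equation}
in every unitary representation of $\SL_2(\F_p)$ without nonzero invariant vectors. Hence $C_p$ has diameter $O(\log p)$. Its girth is at least a constant times $\log p$ \cite{Ma}. Finally, every nontrivial irreducible representation of $\SL_2(\F_p)$ has dimension at least $(p-1)/2$.

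\medskip
\noindent\textbf{Small cancellation.} A \emph{labelling} of a graph gives each oriented edge a letter of $S\cup S^{-1}$. Opposite edges get inverse letters, and distinct edges leaving a vertex get distinct letters. Paths in labelled graphs are understood to be non-backtracking, so their labels are freely reduced words.

Osajda's theorem \cite[Theorem 1]{Os} applies to a sufficiently sparse subsequence of any sequence of finite connected graphs with bounded degree, girth tending to infinity and bounded ratio of diameter to girth. It gives an infinite set $\mathcal P$ of primes, a finite set $S$ and labellings of the graphs $C_q$, $q\in\mathcal P$, such that:
\begin{itemize}
\item[(SC)] If a word of length at least $\frac1{10}\girth C_q$ labels a path in $C_q$, then it labels no other path in $\bigsqcup_{q'\in\mathcal P}C_{q'}$.
\end{itemize}
We fix $\mathcal P$, $S$ and these labellings for the rest of the paper.

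Let $\Gamma$ be a disjoint union of finite connected normal covers of some of the $C_q$, at most one for each $q$, with the lifted labelling. Let $G(\Gamma)$ be the group generated by $S$ whose relators are the labels of the closed paths of $\Gamma$. By (SC), two paths with the same long label differ by a deck transformation, so $\Gamma$ satisfies Gruber's condition $Gr'(1/10)$. Greendlinger's lemma therefore holds (\cite[Lemma 2.13]{Gr} together with \cite[Theorem V.4.4]{LS}):
\begin{itemize}
\item[(Gr)] Every nonempty freely reduced word that is trivial in $G(\Gamma)$ contains a subword that labels a subpath, of length greater than $\frac7{10}|\gamma|$, of some simple closed path $\gamma$ of $\Gamma$.
\end{itemize}

\medskip
\noindent\textbf{Special quotients.} Call a group \emph{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex. Such a complex is nonpositively curved. We need Wise's malnormal special quotient theorem \cite[Theorem 12.2]{Wi}; see also \cite{AGM}.
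\begin{itemize}
\item[(MSQ)] Let $Q$ be hyperbolic and virtually special, and let $H<Q$ be malnormal and quasiconvex. There is a finite index subgroup $\dot H<H$ such that $Q/\langle\!\langle N\rangle\!\rangle$ is hyperbolic and virtually special for every finite index normal subgroup $N$ of $H$ contained in $\dot H$.
\end{itemize}

\section{Local norms}

\begin{defin}\label{defR}
Let $Q$ be a finitely generated group and $\eps>0$. A \emph{local $\eps$-norm} on $Q$ is a norm $\nu(f)=\langle Af,f\rangle^{1/2}$ on $\ell_2(Q;E)$, where $E$ is a finite-dimensional Hilbert space and $A$ is a bounded, positive, invertible operator of finite propagation, such that
\[
\nu(\lambda(g)f)\le(1+\eps)\,\nu(f)\qquad\text{for all }g\in Q,\ f\in\ell_2(Q;E).
\]
The group $Q$ has \emph{property (R)} if, for every $\eps>0$ and every finite $F\subset Q$, there are a local $\eps$-norm $\nu$ and a finitely supported $\xi$ with $\nu(\xi)=1$ and $\nu(\lambda(s)\xi-\xi)\le\eps$ for all $s\in F$.
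\end{defin}

The displayed condition is a commutator estimate. It gives
\[
\|A^{-1/2}\lambda(g)^*[A,\lambda(g)]A^{-1/2}\|\le2\eps+\eps^2,
\]
so $A$ is a linear centralizer in the sense of \cite{CF} whose constant is small \emph{when measured in the norm that $A$ defines}. No bound on $\|A\|$ or $\|A^{-1}\|$ in terms of $\eps$ is required.

\begin{lemma}\label{index}
If a finite index subgroup $Q'$ of $Q$ has property (R), then so does $Q$.
\end{lemma}

\begin{proof}
Write $Q=\bigsqcup_{t\in\mathcal T}tQ'$, so that $\ell_2(Q;E)=\bigoplus_t\lambda(t)\ell_2(Q';E)$. Given a local $\eps$-norm $\nu'$ on $Q'$, put
\[
\nu\Big(\sum_t\lambda(t)f_t\Big)^2=\sum_t\nu'(f_t)^2 .
\]
The associated operator has finite propagation. For $g\in Q$ write $gt=t'h(g,t)$, with $t'\in\mathcal T$ and $h(g,t)\in Q'$. Then $\lambda(g)$ permutes the summands and acts on them through the operators $\lambda(h(g,t))$, so $\nu$ is a local $\eps$-norm. Choose $\nu'$ and $\xi'$ for the finite set $\{h(s,t):s\in F,\ t\in\mathcal T\}$, and take $\xi=|\mathcal T|^{-1/2}\sum_t\lambda(t)\xi'$.
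\end{proof}

Locality allows a norm to be read on a quotient, as long as only a few points are involved.

\begin{lemma}\label{sparse}
Let $\nu$ be a local $\eps$-norm on $Q$ with propagation at most $r\ge1$, and suppose that $C^{-1}\|f\|_2\le\nu(f)\le C\|f\|_2$. Let $M\in\N$, and let $Q\to G$ be a quotient map whose kernel has no nontrivial element of length at most $3Mr$. There is a nonnegative function $\mu$, defined on the vectors of $\ell_2(G;E)$ supported on at most $M$ points, such that:
\begin{itemize}
\item[(a)] $\mu(cf)=|c|\mu(f)$ and $\mu(\lambda(g)f)=\mu(f)$ for $c\in\C$ and $g\in G$.
\item[(b)] For each $U\subset G$ with $|U|\le M$ there is a Hilbert norm $\nu_U$ on $\ell_2(U;E)$ with
\[
C^{-1}\|f\|_2\le\nu_U(f)\le C\|f\|_2,\qquad \nu_U(f)\le\mu(f)\le(1+\eps)\nu_U(f).
\]
\item[(c)] $\mu(f+f')^2=\mu(f)^2+\mu(f')^2$ if the supports are at distance greater than $r$ and have at most $M$ points in total.
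\item[(d)] If $f\in\ell_2(Q;E)$ is supported on at most $M$ points forming a set of diameter at most $r$, then its push-forward $\bar f$ satisfies $\nu(f)\le\mu(\bar f)\le(1+\eps)\nu(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
Every $W\subset G$ of diameter at most $Mr$ has an isometric section $W\to Q$. To see this, fix $x_0\in W$ and a preimage $\tilde x_0$, and send $x\in W$ to a preimage $\tilde x$ nearest to $\tilde x_0$. Given $x,y\in W$, some preimage $y'$ of $y$ satisfies $d(\tilde x,y')=d(x,y)$. Then $d(\tilde y,y')\le 3Mr$, so $y'=\tilde y$. Similarly, two isometric sections that agree at one point agree everywhere. Thus the section is unique up to left multiplication by an element of the kernel. For $f$ supported in $W$, we call its transport $\tilde f$ by such a section a \emph{lift} of $f$.

The \emph{components} of a subset of $G$ are the classes of the equivalence relation generated by $d(x,y)\le r$. If the subset has at most $M$ points, each component has diameter at most $Mr$. Let $f_i$ be the restrictions of $f$ to the components of its support, and define
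\[
\mu(f)^2=\sum_i\ \sup_{h\in Q}\nu(\lambda(h)\tilde f_i)^2 .
\]
This does not depend on the lifts, and (a), (c) and (d) follow at once.

For (b), fix a section over each component $U_j$ of $U$, and put $\nu_U(f)^2=\sum_j\nu(\widetilde{f|_{U_j}})^2$. This is a Hilbert norm with the stated bounds. Each component of $\supp f$ lies in some $U_j$. Two different components inside the same $U_j$ are lifted to sets at distance greater than $r$, so the corresponding vectors are $\nu$-orthogonal. Hence $\nu_U(f)^2=\sum_i\nu(\tilde f_i)^2$ for suitable lifts, and the comparison with $\mu$ follows from Definition \ref{defR}.
\end{proof}

\section{Actions on Rochberg spaces}

We now produce local norms. The analytic family below consists of multiples of the regular representation near $z=0$, and has almost invariant vectors near $z=1$. A Taylor polynomial of high order at $0$ is built from the first regime, but its norm detects the second.

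\begin{theorem}\label{cubes}
The fundamental group $Q$ of a compact nonpositively curved cube complex has property (R). Consequently, every virtually special group has property (R).
\end{theorem}

\begin{proof}
The second assertion follows from the first and Lemma \ref{index}.

Let $V$ be the vertex set of the universal cover. Its degree is bounded, and $Q$ acts on it freely with finitely many orbits. Thus the permutation representation on $\ell_2(V)$ is a finite multiple of the regular representation, and we also denote it by $\lambda$. Finite propagation with respect to $V$ implies finite propagation with respect to $Q$. Fix $o\in V$, a finite set $F\subset Q$ and $\eps>0$.

\smallskip
\emph{Step 1: the analytic family.} The cocycle satisfies $\lambda(g)c_z(x,y)\lambda(g)^{-1}=c_z(gx,gy)$. Hence
\[
\pi_z(g)=c_z(o,go)\lambda(g)
\]
is a representation. It is holomorphic in $z$, and unitary for real $z$. Put $T_z\delta_x=c_z(o,x)\delta_x$. The cocycle identity gives
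\begin{equation}\label{inter}
\pi_z(g)T_z\delta_x=T_z\delta_{gx},\qquad T_z\delta_o=\delta_o .
\end{equation}

Expand $T_z\delta_x=\sum_{j\ge0}z^jT^{(j)}\delta_x$. Each elementary factor of $c_z(o,x)$ is the sum of a diagonal operator and $z$ times an operator of propagation $1$. Therefore $T^{(j)}\delta_x$ is supported in the ball of radius $j$ about $x$. By \eqref{GHbound} and Cauchy's inequalities, $\sup_x\|T^{(j)}\delta_x\|_2<\infty$. Balls of radius $j$ have bounded size, so $T^{(j)}$ is a bounded operator of propagation at most $j$. Also $T^{(0)}=I$.

For $0\le t<1$ and adjacent $x,y$ we have
\[
\|T_t\delta_y-T_t\delta_x\|_2^2=\|c_t(x,y)\delta_y-\delta_x\|_2^2=2-2t .
\]
We can ther9efore fix $t_0\in(0,1)$ with $\|\pi_{t_0}(s)\delta_o-\delta_o\|_2\le\eps$ for all $s\in F$. By \eqref{GHbound} and Cauchy's inequalities again, there is $0<\eta<1-t_0$ such that
\begin{equation}\label{near}
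\|\pi_z(g)-\pi_t(g)\|\le\eps\qquad\text{for } g\in Q,\ t\in[0,t_0],\ |z-t|\le\eta .
\end{equation}
Let $\Omega$ be the open $\eta$-neighbourhood of $[0,t_0]$. Then $\|\pi_z(g)\|\le1+\eps$ on $\Omega$.

\smallskip
\emph{Step 2: the Rochberg space.} Let $\mathcal B$ be the Hilbert space of holomorphic functions on $\Omega$ that are square integrable for area. Let $I_D$ be the closed subspace of functions that vanish to order $D$ at $0$. The quotient $E_D=\mathcal B/I_D$ is $\C[z]/(z^D)$ with a Hilbert norm. Set
\[
\mathcal R_D=E_D\otimes\ell_2(V).
\]
This is the space of Taylor polynomials of degree less than $D$ at $0$ of square integrable holomorphic functions $\Omega\to\ell_2(V)$, with the quotient norm.

Multiplication by $\pi_z(g)$ has norm at most $1+\eps$ on $\mathcal B\otimes\ell_2(V)$ and preserves $I_D\otimes\ell_2(V)$. It induces a triangular Toeplitz operator $\Pi(g)$ on $\mathcal R_D$ with $\|\Pi(g)\|\le1+\eps$.

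Let $J$ be multiplication by $z$ on $E_D$, and put
\[
\mathbf T=\sum_{j<D}J^j\otimes T^{(j)} .
\]
This operator is bounded and has propagation less than $D$. It is invertible because $\mathbf T-I$ is nilpotent. Comparing Taylor coefficients in \eqref{inter} gives $\Pi(g)\mathbf T=\mathbf T\lambda(g)$. Consequently
\[
\nu(f)=\|\mathbf Tf\|_{\mathcal R_D}
\]
is a local $\eps$-norm on $Q$, for every $D$.

\smallskip
\emph{Step 3: the vector.} The point $z_0=t_0+\eta$ is the only point of $\overline\Omega$ with maximal real part. By \eqref{near}, $\|\pi_{z_0}(s)\delta_o-\delta_o\|_2\le2\eps$ for $s\in F$. Let $\varphi_n$ be the function $e^{nz}$, normalized in $\mathcal B$. The probability measures $|\varphi_n|^2\,d\mathrm{Area}$ converge weakly to the point mass at $z_0$. We can thus fix $\varphi=\varphi_n$ such that
\[
\int_\Omega|\varphi(z)|^2\,\|\pi_z(s)\delta_o-\delta_o\|_2^2\,d\mathrm{Area}(z)\le9\eps^2\qquad(s\in F).
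\]
Since $\Omega$ is connected, the subspaces $I_D$ decrease to $\{0\}$. The norm of the class $[\varphi]\in E_D$ therefore tends to $1$ as $D\to\infty$. Fix $D$ for which it is at least $1/2$, and put $\xi=[\varphi]\otimes\delta_o$.

By \eqref{inter}, $\mathbf T\xi$ is the Taylor polynomial of $\varphi(z)\delta_o$, and $\mathbf T\lambda(s)\xi$ is that of $\varphi(z)\pi_z(s)\delta_o$. Hence $\nu(\xi)\ge1/2$ and $\nu(\lambda(s)\xi-\xi)\le3\eps$. Normalizing $\xi$ finishes the proof, as $\eps$ was arbitrary.
\end{proof}

For a tree, $T^{(1)}$ is the shift towards the root, and $\Pi$ with $D=2$ is the triangular Pytlik--Szwarc representation examined in \cite{CF}.

\section{Actions of quotients and of limits}

Lemma \ref{sparse} measures vectors of small support on a quotient. For an arbitrary vector we use that measurement on the large coordinates and the $\ell_2$-norm on the small ones. The transition is spread over a very long logarithmic scale.

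\begin{prop}\label{renorm}
Let $Q$ be generated by a finite set $S$, and let $0<\eps\le1/20$. Let $\nu$ be a local $\eps$-norm on $\ell_2(Q;E)$ with $C^{-1}\|f\|_2\le\nu(f)\le C\|f\|_2$, where $C\ge1$. Let $\xi$ be finitely supported, with $\nu(\xi)=1$ and $\nu(\lambda(s)\xi-\xi)\le\eps$ for $s\in S$.

For every $k\in\N$ there is $\rho$ with the following property. If the kernel of a quotient map $Q\to G$ has no nontrivial element of length at most $\rho$, then there are a norm $\|\cdot\|$ on $\ell_2(G;E)$ and a vector $\bar\xi$ such that:
\begin{itemize}
\item[(a)] The norm is $\lambda(G)$-invariant, and $C^{-1}\|f\|_2\le\|f\|\le2C\|f\|_2$.
\item[(b)] Every subspace of dimension at most $k$ is $(1+\eps)^7$-Euclidean.
\item[(c)] $\|\lambda(s)\bar\xi-\bar\xi\|\le2\eps$ for $s\in S$, and $\|\lambda(g)\bar\xi-\bar\xi\|\ge1$ for all but finitely many $g\in G$.
\end{itemize}
\end{prop}

\begin{proof}
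We may increase $k$, so assume $k\ge1+4C^4/\eps^2$. Let $\xi$ be supported in the ball of radius $R$ about the identity, and let $r\ge2R+2$ bound the propagation of $\nu$. Choose $\tau\in(0,1)$ such that, whenever $f$ is $\xi$ or one of the vectors $\lambda(s)\xi-\xi$, every nonzero value of $f$ has norm at least $2\tau\|f\|_2$. Put
\[
L=\frac{C^2\sqrt k}{\eps},\qquad M=\lceil k\,e^{2L}\tau^{-2}\rceil,\qquad\rho=3Mr .
\]
Let $\mu$ and the norms $\nu_U$ be given by Lemma \ref{sparse}.

Let $\theta:[0,\infty)\to[0,\pi/2]$ be the continuous function that is $0$ on $[0,\tau e^{-L}]$, is $\pi/2$ on $[\tau,\infty)$, and is affine in $\log t$ in between. For nonzero $f\in\ell_2(G;E)$ define
\[
\theta_f(x)=\theta\Big(\frac{|f(x)|}{\|f\|_2}\Big),\qquad
\mathcal N(f)^2=\|(\cos\theta_f)f\|_2^2+\mu\big((\sin\theta_f)f\big)^2 ,
\]
and let $\mathcal N(0)=0$. The vector $(\sin\theta_f)f$ is supported on at most $e^{2L}\tau^{-2}\le M$ points, so this makes sense. The function $\mathcal N$ is absolutely homogeneous and $\lambda(G)$-invariant, and
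\begin{equation}\label{Nbounds}
C^{-1}\|f\|_2\le\mathcal N(f)\le2C\|f\|_2 .
\end{equation}

\smallskip
\noindent\textbf{Claim.} \emph{Every subspace $Y$ of dimension at most $k$ carries a Hilbert norm $q$ with $q\le\mathcal N\le(1+\eps)^3q$.}
\smallskip

Let $(f_i)$ be an $\ell_2$-orthonormal basis of $Y$, and put $\psi(x)=(\sum_i|f_i(x)|^2)^{1/2}$. Then $\sum_x\psi(x)^2\le k$, so the set $U=\{x:\psi(x)>\tau e^{-L}\}$ has at most $M$ points. Put $\theta_Y=\theta\circ\psi$, and for $f\in Y$ define
\begin{align*}
q_Y(f)^2&=\|(\cos\theta_Y)f\|_2^2+\nu_U\big((\sin\theta_Y)f\big)^2,\\
\mathcal N_U(f)^2&=\|(\cos\theta_f)f\|_2^2+\nu_U\big((\sin\theta_f)f\big)^2 .
\end{align*}
The function $\theta_Y$ does not depend on $f$, so $q_Y$ is a Hilbert norm.

Let $f\in Y$ with $\|f\|_2=1$. By Cauchy--Schwarz, $|f(x)|\le\psi(x)$. Hence $(\sin\theta_f)f$ is supported in $U$, and $\mathcal N_U(f)\le\mathcal N(f)\le(1+\eps)\mathcal N_U(f)$. Using $t\log(1/t)\le1/e$ for $0<t\le1$, we get
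\[
|f(x)|\,|\theta_Y(x)-\theta_f(x)|\le\frac{\pi}{2L}|f(x)|\log\frac{\psi(x)}{|f(x)|}\le\frac{\psi(x)}{L}
\]
wherever $f(x)\ne0$. The map $t\mapsto(\cos t,\sin t)$ is $1$-Lipschitz and $\nu_U\le C\|\cdot\|_2$. The triangle inequality therefore gives
\[
|q_Y(f)-\mathcal N_U(f)|\le\frac{C\sqrt k}{L}=\frac{\eps}{C}.
\]
Both $q_Y(f)$ and $\mathcal N_U(f)$ are at least $C^{-1}$, so their ratio lies between $(1+\eps)^{-1}$ and $1+\eps$. The Claim follows with $q=q_Y/(1+\eps)$.

\smallskip
The function $\mathcal N$ need not be convex. We put
\[
\|f\|=\inf\Big\{\sum_i\mathcal N(h_i): f=\sum_i h_i\text{ is a finite sum}\Big\}.
\]
By \eqref{Nbounds} this is a norm satisfying (a). We use Maurey's empirical method \cite{Mau} to show that
\begin{equation}\label{convex}
\|f\|\le\mathcal N(f)\le(1+\eps)^4\|f\| .
\end{equation}

Only the second inequality needs proof. Let $f=\sum_ih_i$ with $h_i\neq0$ and $\sum_i\mathcal N(h_i)=1$. Let $Z$ be the random vector that equals $h_i/\mathcal N(h_i)$ with probability $\mathcal N(h_i)$. Its mean is $f$, and $\|Z\|_2\le C$. The average $\bar Z$ of $k-1$ independent copies satisfies $\E\|f-\bar Z\|_2^2\le C^2/(k-1)$. Fix an outcome $Z_1,\dots,Z_{k-1}$ for which $\|f-\bar Z\|_2\le C/\sqrt{k-1}$. Then
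\[
\mathcal N(f-\bar Z)\le\frac{2C^2}{\sqrt{k-1}}\le\eps .
\]
Apply the Claim to the span of $f,Z_1,\dots,Z_{k-1}$. Since $q(Z_j)\le\mathcal N(Z_j)=1$,
\[
\mathcal N(f)\le(1+\eps)^3\big(q(\bar Z)+q(f-\bar Z)\big)\le(1+\eps)^4 .
\]
This proves \eqref{convex}. Together with the Claim, it proves (b).

Finally, let $\bar\xi$ be the push-forward of $\xi$. The quotient map is isometric on the ball of radius $R+1$. By the choice of $\tau$, we have $\theta_f=\pi/2$ on $\supp f$, and so $\mathcal N(f)=\mu(f)$, in the two cases
\[
f=\lambda(s)\bar\xi-\bar\xi\quad(s\in S),\qquad f=\lambda(g)\bar\xi-\bar\xi\quad(|g|>2R+r).
\]
In the first case Lemma \ref{sparse}(d) gives $\|f\|\le(1+\eps)\eps\le 2\eps$. In the second, parts (a), (c) and (d) of that lemma give $\mu(f)^2=2\mu(\bar\xi)^2\ge2$. Hence $\|f\|\ge\sqrt2\,(1+\eps)^{-4}\ge1$.
\end{proof}

Each application of the proposition deals with one scale. A proper action is obtained by adding up the scales, as one does for the Haagerup property \cite{BCV}.

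\begin{corollary}\label{limit}
Fix $\omega$ as in Theorem \ref{main}. To every $n\in\N$ and every group $Q$ with property (R) and finite generating set $S$, one can assign a number $\rho(Q,n)$ so that the following holds.

Suppose that, for every $n$, a group $G$ is a quotient of a group $G_n$ with property (R), compatibly with the generating set $S$. Suppose that the kernel has no nontrivial element of length at most $\rho(G_n,n)$. Then $G$ satisfies (b) and (c) of Theorem \ref{main}.
\end{corollary}

\begin{proof}
Put $\eps_n=2^{-n}/20$. For $Q$ and $\eps_n$, choose $\nu$, $\xi$ and $C$ as in Proposition \ref{renorm}. Then choose $k\ge n$ with $\omega(k)\ge2C^2$, and let $\rho(Q,n)$ be the resulting $\rho$.

Given $G$, let $C_n$ and $k_n$ be the constants chosen for $(G_n,n)$. Let $X_n$ and $\bar\xi_n$ be the space and vector supplied by Proposition \ref{renorm}. For $m\in\N$ set
\[
X=\Big(\bigoplus_{n\ge m}X_n\Big)_{\ell_2},\qquad
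\beta(g)=\big(\lambda(g)\bar\xi_n-\bar\xi_n\big)_{n\ge m}.
\]
The $n$-th coordinate of $\beta(g)$ has norm at most $2\eps_n|g|$, so $\beta(g)\in X$. Thus $\beta$ is a cocycle for the isometric representation $\bigoplus_n\lambda$. For each $n$, the $n$-th coordinate has norm at least $1$ outside a finite subset of $G$. Hence $\|\beta(g)\|\to\infty$, and the affine action is proper.

If all the coordinate projections of a subspace $Y\subset X$ are $c$-Euclidean, then so is $Y$: add the squares of the Hilbert norms. Let $\dim Y=j$. If $j\le k_n$, the projection in $X_n$ is $(1+\eps_n)^7$-Euclidean, and $(1+\eps_n)^7\le2\le\omega(j)$. If $j>k_n$, it is $2C_n^2$-Euclidean, and $2C_n^2\le\omega(k_n)\le\omega(j)$. So $Y$ is $\omega(j)$-Euclidean. If moreover $j\le m$, then $Y$ is $(1+\eps_m)^7$-Euclidean. Taking $m$ large gives (b).

For large $m$ the space $X$ is superreflexive. Passing to an equivalent invariant norm that is uniformly convex and uniformly smooth gives (c).
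\end{proof}

\section{Relator graphs}

We need quotients that keep property (R) and yet accumulate an obstruction to Hilbertian embeddings. The first two lemmas allow (MSQ) to be applied repeatedly.

Let $\Gamma$ be a \emph{finite} union of covers as in Section 2, possibly empty. Let $\ell$ be the largest length of a simple closed path in $\Gamma$, with $\ell=0$ if $\Gamma$ is empty. Let $q\in\mathcal P$ be a prime not used in $\Gamma$. Call a word \emph{admissible} if it labels a path in $C_q$, and call a path in the Cayley graph of $G(\Gamma)$ admissible if its label is. By (SC), an admissible word that also labels a subpath of a simple closed path $\gamma$ of $\Gamma$ has length less than $|\gamma|/10$.

\begin{lemma}\label{quadr}
Let $\alpha$ and $\alpha'$ be admissible paths in the Cayley graph of $G(\Gamma)$, with initial points $\alpha_-,\alpha'_-$ and final points $\alpha_+,\alpha'_+$. If they have no common subpath of length greater than $m$, then
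\[
|\alpha|\le d(\alpha_-,\alpha'_-)+d(\alpha_+,\alpha'_+)+m+\ell .
\]
\end{lemma}

\begin{proof}
Suppose not. Let $u$ and $v$ be the labels of $\alpha$ and $\alpha'$. Let $x$ and $y$ be geodesic words from $\alpha'_-$ to $\alpha_-$ and from $\alpha_+$ to $\alpha'_+$. The word $x\,u\,y\,v^{-1}$ is trivial in $G(\Gamma)$. We reduce it freely.

At most $|x|+|y|$ letters of $u$ cancel against $x$ and $y$. Letters of $u$ can cancel against $v^{-1}$ only after $y$ has disappeared, and those letters describe a common subpath of $\alpha$ and $\alpha'$. The reduced word is therefore $x'u'y'v'^{-1}$, where $x',u',y',v'$ are subwords of $x,u,y,v$ and $|u'|>\ell$.

By (Gr) it contains a subword $s$ that labels more than $\frac7{10}$ of a simple closed path $\gamma$. Since $|s|\le\ell<|u'|$, the word $s$ lies either in $x'u'$ or in $u'y'v'^{-1}$. Its parts in $u'$ and in $v'^{-1}$ are admissible, so each is shorter than $|\gamma|/10$. Its part in $x'$ or in $y'$ is geodesic, so it has length at most $|\gamma|/2$. Hence $|s|<\frac7{10}|\gamma|$, a contradiction.
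\end{proof}

Reading labels along loops at the identity vertex of $C_q$ defines a homomorphism from $\Phi(q)=\pi_1(C_q)$ to $G(\Gamma)$.

\begin{lemma}\label{malnormal}
This homomorphism is injective, and its image $H$ is undistorted and malnormal. In particular, $H$ is quasiconvex if $G(\Gamma)$ is hyperbolic.
\end{lemma}

\begin{proof}
Apply Lemma \ref{quadr} with $\alpha'$ the trivial path at $\alpha_-$. It shows that a non-backtracking loop of length $n$ is sent to an element of length at least $n-\ell$. So the homomorphism is a quasi-isometric embedding. Its kernel is finite, hence trivial, because $\Phi(q)$ is free.

Suppose that $hg=gh'$, with $h,h'\in H\setminus\{1\}$ and $g\in G(\Gamma)$. Let $\alpha$ start at $1$ and carry the label of the non-backtracking loop representing $h^n$. Let $\alpha'$ start at $g$ and carry the label of the loop representing $h'^n$. Their final points are $h^n$ and $h^ng$, so both distances in Lemma \ref{quadr} equal $|g|$. Since $|\alpha|\to\infty$ with $n$, for large $n$ the two paths share a subpath longer than $\girth C_q$.

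By (SC), the two corresponding subpaths of the loops in $C_q$ coincide. Let $u$ and $v$ be the labels of the initial segments of $\alpha$ and $\alpha'$ that lead to the common subpath. Then $u=gv$ in $G(\Gamma)$, and $u,v$ label paths in $C_q$ from the identity vertex to one and the same vertex. Hence $g=uv^{-1}\in H$.
\end{proof}

Now let $\Gamma$ be any union of covers, finite or not, and let $\Theta$ be one of its components. Fix a base vertex in $\Theta$. Reading labels from it defines a $1$-Lipschitz map $\iota:\Theta\to G(\Gamma)$. The following fact is standard \cite{Gr}, and we include the short proof.

\begin{lemma}\label{inject}
The map $\iota$ is injective.
\end{lemma}

\begin{proof}
Otherwise some nontrivial geodesic of $\Theta$ has a label that is trivial in $G(\Gamma)$. By (Gr), a subword of this label also labels more than $\frac7{10}$ of a simple closed path $\gamma$. By (SC), the two occurrences project to the same path in the same graph $C_q$. So $\gamma$ lies in $\Theta$, and a deck transformation carries one occurrence to the other. The geodesic then contains more than half of a closed path, which is impossible.
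\end{proof}

We have no control on the subgroup $\dot H$ in (MSQ). The next lemma shows that this does not matter. Its proof uses the argument by which property $(\tau)$ yields dimension expanders \cite{LZ}.

\begin{lemma}\label{gap}
Let $\Phi_0$ be a normal subgroup of finite index in $\Phi$, and put $\Lambda=\Phi/\Phi_0$. Let $p\ge4|\Lambda|+1$ be prime, and put $K=\SL_2(\F_p)$. Then $\Phi/(\Phi_0\cap\Phi(p))=\Lambda\times K$.

On $\ell_2(\Lambda\times K)$, let $\E_K$ be the average over the second coordinate, and let
\[
Pf(x)=\tfrac12f(x)+\tfrac18\sum_{s\in\{a^{\pm1},b^{\pm1}\}}f(xs).
\]
Then $P$ commutes with $\E_K$, and $\|P(I-\E_K)\|\le\vartheta:=1-\kappa^4/128$.
\end{lemma}

\begin{proof}
Every nontrivial irreducible representation of $K$ has dimension at least $2|\Lambda|$. The quotient of $K$ by the image of $\Phi_0$ is also a quotient of $\Lambda$, so it must be trivial. Thus $\Phi_0$ maps onto $K$, which gives the first assertion.

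The range of $I-\E_K$ is invariant under right translations. It is an orthogonal sum of representations $\sigma\otimes\sigma'$, with $\sigma$ irreducible for $\Lambda$ and $\sigma'$ irreducible and nontrivial for $K$. Let $\zeta$ be a unit vector in one of them. Let $B$ be the partial trace, over the space of $\sigma$, of the rank one projection onto $\zeta$. This is a positive operator of trace $1$ and rank at most $|\Lambda|$. Passing from $\zeta$ to $s\zeta$ replaces $B$ by $\sigma'(s)B\sigma'(s)^*$. By the Powers--St{\o}rmer inequality \cite{PSt},
\[
\|\sigma'(s)B^{1/2}\sigma'(s)^*-B^{1/2}\|_{HS}^2\le\|\sigma'(s)B\sigma'(s)^*-B\|_{1}\le2\|s\zeta-\zeta\| .
\]

The operators invariant under conjugation by $\sigma'$ are the scalars. The projection of the unit vector $B^{1/2}$ onto them has squared norm
\[
\frac{(\operatorname{tr}B^{1/2})^2}{\dim\sigma'}\le\frac{|\Lambda|}{\dim\sigma'}\le\frac12 .
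\]
Applying \eqref{selberg} to the traceless part of $B^{1/2}$, we find $s\in\{a,b\}$ with $\kappa^2/2\le2\|s\zeta-\zeta\|$. Therefore
\[
0\le\langle P\zeta,\zeta\rangle=1-\tfrac18\big(\|a\zeta-\zeta\|^2+\|b\zeta-\zeta\|^2\big)\le1-\frac{\kappa^4}{128}.
\]
Since $P$ is self-adjoint and preserves each summand, the estimate follows.
\end{proof}

\section{The group}

\begin{proof}[Proof of Theorem \ref{main}]
We construct primes $q_1<q_2<\cdots$ in $\mathcal P$ and finite normal covers $\Theta_n\to C_{q_n}$ such that each group
\[
G_n=G(\Theta_1\sqcup\dots\sqcup\Theta_n)
\]
is hyperbolic and virtually special. By Theorem \ref{cubes} each $G_n$ then has property (R), so the number $\rho_n=\rho(G_n,n)$ of Corollary \ref{limit} is defined. We start with the free group $G_0$ on $S$.

Suppose that $G_{n-1}$ has been constructed. Choose $q_n\in\mathcal P$, larger than the previous primes, with
\begin{equation}\label{lacunary}
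\girth C_{q_n}>2\rho_j\qquad\text{for all }1\le j<n .
\end{equation}
By Lemma \ref{malnormal}, the labelling identifies $\Phi(q_n)$ with a malnormal quasiconvex subgroup $H$ of $G_{n-1}$. Let $\dot H$ be given by (MSQ), and regard it as a finite index subgroup of $\Phi(q_n)$. Let $\Phi_n$ be its normal core in $\Phi$, and put $\Lambda_n=\Phi/\Phi_n$. Choose a prime $p_n\ge4|\Lambda_n|+1$, and put
\[
K_n=\SL_2(\F_{p_n}),\qquad N_n=\Phi_n\cap\Phi(p_n).
\]
Let $\Theta_n$ be the Cayley graph of $\Phi/N_n=\Lambda_n\times K_n$ with respect to $a$ and $b$. It is a normal cover of $C_{q_n}$ with fundamental group $N_n\subset\dot H$. Thus $G_n=G_{n-1}/\langle\!\langle N_n\rangle\!\rangle$ is hyperbolic and virtually special. This completes the induction. Put
\[
G=G\Big(\bigsqcup_n\Theta_n\Big).
\]

\smallskip
\emph{Proof of (b) and (c).} By Corollary \ref{limit}, it suffices to show that the kernel of $G_n\to G$ has no nontrivial element of length at most $\rho_n$. Suppose it has one, and represent it by a word that is geodesic in $G_n$. By (Gr), this word contains more than half of the label of a simple closed path $\gamma$ in some $\Theta_m$. Then $\girth C_{q_m}\le|\gamma|<2\rho_n$, so $m\le n$ by \eqref{lacunary}. But then the word can be shortened in $G_n$, a contradiction.

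\smallskip
\emph{Proof of (a).} Let $Y$ be uniformly curved, and let $F:G\to Y$ be $c$-Lipschitz. Choose $m$ with $\Delta_Y(\vartheta^m)\le1/4$. Fix $n$, give $\Lambda_n\times K_n$ its uniform probability measure, and use the operators $P$ and $\E_K$ of Lemma \ref{gap}.

The operator $\frac12P^m(I-\E_K)$ is contractive on $L_1$ and $L_\infty$, and has norm at most $\vartheta^m$ on $L_2$. Hence $P^m(I-\E_K)$ has norm at most $1/2$ on $L_2(Y)$. Let $f=F\circ\iota:\Theta_n\to Y$ and $h=(I-\E_K)f$. Since $f$ is $c$-Lipschitz, $\|f-P^mf\|_{L_2(Y)}\le mc$. From
\[
h=P^m(I-\E_K)h+(I-\E_K)(f-P^mf)
\]
we get $\|h\|_{L_2(Y)}\le\frac12\|h\|_{L_2(Y)}+2mc$, that is, $\|h\|_{L_2(Y)}\le4mc$. It follows that
\begin{equation}\label{poincare}
\frac{1}{|\Lambda_n||K_n|^2}\sum_{x\in\Lambda_n}\ \sum_{y,y'\in K_n}\|F(\iota(x,y))-F(\iota(x,y'))\|^2\le64\,m^2c^2 .
\end{equation}
The bound does not depend on $n$.

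On the other hand, $\iota$ is injective by Lemma \ref{inject}, and $|K_n|\to\infty$ because $p_n>|\Lambda_n|\ge|\SL_2(\F_{q_n})|$. Fix $R$, and let $B_R$ be the ball of radius $R$ in $G$. The proportion of triples $(x,y,y')$ with $d(\iota(x,y),\iota(x,y'))\le R$ is at most $|B_R|/|K_n|$, which tends to $0$. If $F$ were a coarse embedding, the left side of \eqref{poincare} would therefore tend to infinity. So $F$ is not a coarse embedding.
\end{proof}

\section{Variations and comments}

\subsection{Why averaging must fail}
For an amenable group, averaging turns a local $\eps$-norm into an invariant Hilbert norm within a factor $1+\eps$ of it. This is the Hilbertian case of the principle in \cite{CF} that centralizers of amenable groups are close to equivariant maps.

Suppose instead that $Q$ is non-amenable, and let $\nu,\xi$ be as in Definition \ref{defR}, with $F$ a generating set. If an invariant Hilbert norm $\nu'$ satisfies $\nu\le\nu'\le c\,\nu$, then $(\lambda,\nu')$ is unitarily equivalent to a multiple of the regular representation. In it the generators move $\xi$ by at most $c\,\eps\,\nu'(\xi)$. Hence $c\ge c_Q/\eps$, for a constant $c_Q>0$ that depends only on $Q$ and $F$. In Proposition \ref{renorm} we recover exact invariance at small cost only because we give up the parallelogram law in high dimensions.

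\subsection{The linear part of the action}
In Theorem \ref{main}(b), every summand $X_n$ is isomorphic to Hilbert space, and $G$ acts on it by a finite multiple of its regular representation. Every coordinate of the cocycle is a coboundary. All the new behaviour comes from the norms, whose distances to Hilbert space must tend to infinity.

\subsection{Genuine expanders}
We have proved only a relative spectral gap for the graphs $\Theta_n$, since we know nothing about the expansion of $\Lambda_n$. We do not know whether a finitely generated group that coarsely contains a genuine expander can act properly on a uniformly convex space. Nor do we know whether the group in Theorem \ref{main} can be chosen finitely presented.

\end{document}
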